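\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cV{{\mathcal V}}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[Periodic solutions of the Toda lattice]
{Periodic sigma-function solutions of the Toda lattice:
a bound independent of the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Toda's exponential lattice has elliptic solutions of every spatial period,
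and infinitely many of them come from the same elliptic curve.
Kodama, Matsutani and Previato attached to each point of a hyperelliptic
curve a solution in terms of the Kleinian sigma function, and proved that
it is periodic exactly when the point is a common zero of certain division
polynomials. In this paper we show that on a hyperelliptic curve of
sufficiently large genus at most ten points satisfy this criterion, all
periods being counted together. Four points occur in every genus.
We prove the same bound for the two-dimensional lattice when one of its two
points is fixed. It follows that, in genus at least two, the number of
non-Weierstrass points in a torsion packet of a hyperelliptic curve is
bounded by an absolute constant. The key is an inequality for the capacities
of the spectra, valid at every place of a number field.
\end{abstract}

\tableofcontents

\section{Introduction}

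Toda \cite{To} solved his lattice equation by means of an addition formula
for elliptic functions. Kodama, Matsutani and Previato \cite{KMP} carried
this construction over to a hyperelliptic curve $X_g$ of any genus $g$.
A non-Weierstrass point $P\in X_g$ gives a solution of the Toda lattice,
and a pair of points gives a solution of the lattice with two times.
Their main result \cite[Theorems 6.3 and 6.11]{KMP} is that the solution
attached to $P$ has spatial period $N$ if and only if $P$ lies in the set
$\Xi_{2N}$ of common zeros of $2g-1$ consecutive division polynomials.
It does not say how many such points there are. Our subject is the size of
\[
   \Xi:=\bigcup_{N>g}\Xi_{2N},
\]
which counts all the periodic solutions that the construction yields on
one curve.

We first recall what is known. By Cantor's work \cite{C}, $\Xi$ is the set
of non-Weierstrass points of $X_g$ that have finite order in the Jacobian.
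There are no such points of order at most $2g$ \cite{Z}, and none at all
on a generic curve of genus $g\ge2$ \cite[Theorem 7.1]{PS}, although each
period $N>g$ is realized on some curve \cite{G}. For a fixed period,
Boxall \cite[Theorem 1.2]{Bo} proved
$\#\Xi_{2N}\le 4(N+1)(N-g)$. Bekker and Zarhin \cite{BZ} showed that for each
$g\geq2$ only finitely many curves have six points of order $2g+1$, and
asked whether there are any when $g>2$.

For all periods together, the finiteness of $\Xi$ when $g\ge 2$ is a case
of Raynaud's theorem \cite{R}. K\"uhne \cite{Ku} and Yuan \cite{Y} gave
bounds depending only on $g$. Yu, Yuan and Zhou \cite{YYZ} obtained the
explicit bound $3.2\cdot10^{11}g^{17/3}$, after Looper, Silberman and Wilms
\cite{LSW} had found a quadratic one over function fields.
These four results apply to all curves and bound a whole torsion packet.
Such a bound has to grow with $g$, because the $2g+2$ Weierstrass points
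of $X_g$ lie in one packet.

In this article we prove that, for hyperelliptic curves, the Weierstrass
points account for all of the growth. There is an absolute constant $g_0$
such that
\[
    \#\Xi\le 10 \qquad\text{for every $X_g$ with $g\ge g_0$}
\]
(Theorem \ref{thm:main}). The same theorem treats the lattice with two
times, whose periodicity is not discussed in \cite{KMP}: for a fixed first
point, at most ten second points give a periodic solution. Together with
the uniform bounds above for $g<g_0$, this bounds $\#\Xi$ by one constant
for all $g\ge2$ (Corollary \ref{cor:all}). Since $\#\Xi\geq4$ occurs in
every genus (Example \ref{ex:four}), the order of growth is optimal.
We do not determine whether ten can be replaced by four. Some restriction
on the genus is needed for the bound ten, as there is a curve of genus two
with $\#\Xi=28$ \cite{FS}.

The method is as follows. A periodic solution has a Hill discriminant,
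whose leading coefficient measures the capacity of the spectrum at each
place of a number field. Every branch point of $X_g$ is joined to another
one inside the spectrum, and this bounds the capacity from below.
Given six discriminants, we distribute the branch points among them by the
Laplace expansion of a Cauchy determinant. The result is a quantity that
is non-negative at the finite places and positive at the infinite ones,
while its sum over all places is zero by the product formula.

Several of the ideas have a history. The link between Pell's equation and
capacity is classical; see Serre \cite{Se}. Summing local energy estimates
to bound torsion points is the strategy of DeMarco, Krieger and Ye
\cite{DKY} and of \cite{LSW,YYZ}. The replacement of points by small
circles is taken from Favre and Rivera-Letelier \cite{FRL}. The comparison
with the mutual distances of the branch points was suggested by de Jong's
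formulae \cite{dJ} for the admissible pairing of Weierstrass points.
The new ingredient is the local inequality of Section \ref{sec:local},
whose constants do not depend on the genus.

\section{Genus-one case}

In this Section, we describe the objects of the proof in the case where
there is no bound. Let $X_1=\CC/\Lambda$, and let $P$ be a point with
coordinate $v$, where $2v\notin\Lambda$. Toda's solution is built from
the sequence $\wp(u+2jv)$, $j\in\ZZ$. It has period $N$ precisely when
$2Nv\in\Lambda$, so that $\#\Xi_{2N}=4N^2-4$.

For such a point there is an elliptic function $\phi$ with a pole of order
$N$ at $v$ and a zero of order $N$ at $-v$, which we scale so that
$\phi(u)\phi(-u)=1$. Then $\Phi=\phi+\phi^{-1}$ is a rational function of
$x=\wp(u)$ with a single pole, and
\[
    \phi^2-\Phi\,\phi+1=0 .
\]
This equation has the form of the spectral curve of the periodic lattice.
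The function $\phi$ is the Floquet multiplier, $\Phi$ is the Hill
discriminant, and $\Phi^{-1}([-2,2])$ is the spectrum. The band edges,
that is, the zeros of odd order of $\Phi^2-4$, are the four branch points.

Thus four given points are the band edges of discriminants with infinitely
many different poles. We shall see that a large set of band edges allows
at most five.

\section{Hyperelliptic curve $X_g$ and the periodicity condition}

In this Section, we translate periodicity into a system of Pell equations.

\subsection{The sigma-function solutions}
Let $X_g$ be the smooth complex projective curve $y^2=f(x)$, where $f$ is
monic and separable of degree $2g+1$, and let $\iota$ be its hyperelliptic
involution. We write $\CC^g/\Lambda$ for the Jacobian, $w$ for the Abel map
based at $\infty$, and $\sigma$ for the Kleinian sigma function, normalized
as in \cite{KMP}. For non-Weierstrass points $P_1,P_2$ with
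$P_2\ne\iota P_1$, put
\[
  D_j=\sum_{i=1}^g x(P_j)^{i-1}\frac{\partial}{\partial u_i},\qquad
  \cV_{P_1,P_2}=-D_1D_2\log\sigma,\qquad c=w(P_1)+w(P_2).
\]
The sequence $\cV_{P_1,P_2}(u+jc)$, $j\in\ZZ$, gives the solution of the
Toda lattice when $P_1=P_2$, and of the lattice with two times otherwise
\cite[Theorems 5.4 and 5.5]{KMP}. We say that it has period $N$ if
$\cV_{P_1,P_2}(u+Nc)=\cV_{P_1,P_2}(u)$ for all $u$.

\begin{lemma}\label{lm:per}
The solution has period $N$ if and only if $Nc\in\Lambda$.
\end{lemma}

\begin{proof}
The function $\cV_{P_1,P_2}$ is $\Lambda$-periodic, which gives one
direction. The divisor $\Theta$ of $\sigma$ on the Jacobian is reduced and
irreducible. It defines a principal polarization, so no non-zero
translation preserves it. In particular, neither $D_1\sigma$ nor
$D_2\sigma$ vanishes identically on $\Theta$. Hence
$\cV_{P_1,P_2}=(D_1\sigma\,D_2\sigma-\sigma D_1D_2\sigma)/\sigma^2$ has
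polar divisor $2\Theta$. If the period is $N$, then translation by $Nc$
preserves $\Theta$.
\end{proof}

By \cite{C} (see also \cite[Section 6]{KMP}), for $N>g$ the set $\Xi_{2N}$
consists of the non-Weierstrass points $P$ with $2Nw(P)\in\Lambda$. We may
therefore forget the division polynomials and regard $\Xi$ as the set of
non-Weierstrass torsion points. A \emph{torsion packet} is a class for the
equivalence relation ``$P-P'$ has finite order in the Jacobian''.
By Lemma \ref{lm:per}, the solution $\cV_{P_1,P_2}$ is periodic exactly when
$P_2$ lies in the packet of $\iota P_1$.

\subsection{Pell configurations}

\begin{definition}\label{def:pell}{\rm
Let $k\in\{1,2\}$, let $n\ge4$ be even, and let $\FF$ be a field of
characteristic zero. A \emph{Pell configuration} of size $n$ over $\FF$
consists of disjoint sets $E=\{e_1,\dots,e_n\}$ and $T$ in $\FF$, with $n$
and $s:=6k$ elements, an integer $N\geq1$, and functions
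$\Phi_\tau\in\FF(t)$, indexed by the $k$-element subsets $\tau\subset T$,
with the following properties.
\begin{itemize}
\item[(a)] The poles of $\Phi_\tau$ on $\PP^1$ are the points of $\tau$,
and each has order $N$.
\item[(b)] $\Phi_\tau^2-4$ is the product of $\prod_i(t-e_i)$ and a square
in $\FF(t)$.
\end{itemize}
}\end{definition}

Over an algebraically closed field, (b) says that $E$ is the set of zeros
of odd order of $\Phi_\tau^2-4$ on $\PP^1$.

\begin{proposition}\label{prop:pell}
Suppose that $\#\Xi>10$, or that some torsion packet of $X_g$ contains
twelve non-Weierstrass points. Then there is a Pell configuration of size
$2g+2$ over a number field.
\end{proposition}

\begin{proof}
If a packet contains a Weierstrass point, or two points exchanged by
$\iota$, then all its points are torsion. So there are two cases. Either
there are six points of $\Xi$ with distinct $x$-coordinates, and we put
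$k=1$; or there are twelve non-Weierstrass points of one packet with
distinct $x$-coordinates, and we put $k=2$.

Choose a coordinate $t$ on the $x$-line in which the set $E$ of branch
points and the image $T$ of the chosen points are finite. Let $P_p$ be the
chosen point over $p\in T$. Put $\Delta=P_p$ if $\tau=\{p\}$, and
$\Delta=P_p+\iota P_q$ if $\tau=\{p,q\}$. For a suitable $N$, independent
of $\tau$, there is a function $\phi$ with divisor $N(\iota\Delta-\Delta)$.
We scale it so that $\phi\cdot(\phi\circ\iota)=1$. Then
$\Phi_\tau=\phi+\phi^{-1}$ is invariant under $\iota$ and satisfies (a).
The function $\phi-\phi^{-1}$ is anti-invariant and its square is
$\Phi_\tau^2-4$, which gives (b).

With $q_\tau=\prod_{p\in\tau}(t-p)$ and $\Phi_\tau=A_\tau/q_\tau^N$, the two
conditions say that $A_\tau$ and some $B_\tau$ are polynomials with
\[
 A_\tau^2-B_\tau^2\prod_i(t-e_i)=4q_\tau^{2N},\qquad
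 \deg A_\tau\le kN,\qquad A_\tau(p)\ne0\quad(p\in\tau).
\]
Take the $\QQ$-algebra generated by $E$, $T$ and the coefficients of these
polynomials, and invert the $A_\tau(p)$ and the differences of distinct
points of $E\cup T$. Its quotient by a maximal ideal is a number field,
over which we obtain a Pell configuration.
\end{proof}

\section{The capacity of the spectrum}

In this Section, we attach a real number to a Pell configuration at each
place, and we estimate the part of it that comes from the $\Phi_\tau$.

Here and in Section \ref{sec:local} the configuration is defined over
$\CC_v$, which is either $\CC$ or the completed algebraic closure of a
non-archimedean local field of characteristic zero. We put $\ve=1$ in the
first case and $\ve=0$ in the second. All implied constants are absolute;
thus a term $O(\ve X)$ is zero when $\ve=0$. The symbol $\Av$ denotes an
arithmetic mean, and $\ell(\xi,\xi')=-\log|\xi-\xi'|$.

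\subsection{The local invariant}
For $p\in\tau$, let $\lambda_{\tau,p}\neq0$ be the value of
$(t-p)^N\Phi_\tau$ at $p$. We put
\[
 r_\tau=\frac1{k^2N}\sum_{p\in\tau}\log|\lambda_{\tau,p}| ,
\]
and, with $p,q$ running over $T$,
\[
 I=\Av_{i\ne j}\ell(e_i,e_j),\qquad J=\Av_{i,\,p}\ell(e_i,p),\qquad
 H=\Av_{p\ne q}\ell(p,q).
\]

\begin{definition}{\rm
With $b:=2.698$, the \emph{energy} of the configuration is
\begin{equation}\label{eq:E}
   \cE=b\,(I-2J)+\Big(b-\frac1k\Big)H-\Av_\tau r_\tau .
\end{equation}
}\end{definition}

\begin{lemma}
The energy is unchanged by a M\"obius transformation $\chi$ that keeps
$E\cup T$ finite.
\end{lemma}

\begin{proof}
Let $j=-\frac12\log|\chi'|$, with means $j_E$ and $j_T$ over $E$ and $T$.
The transformation adds $j(\xi)+j(\xi')$ to $\ell(\xi,\xi')$ and multiplies
$\lambda_{\tau,p}$ by $\chi'(p)^N$. So $I$, $J$, $H$ and $\Av r_\tau$
increase by $2j_E$, $j_E+j_T$, $2j_T$ and $-2j_T/k$. These changes cancel
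in \eqref{eq:E}.
\end{proof}

Fix $p_0\in T$. Applying $t\mapsto1/(t-t_0)$ with $t_0$ close to $p_0$,
we assume from now on that
\begin{equation}\label{eq:norm}
   |p_0|>10\,|\xi|\qquad\text{for all other }\xi\in E\cup T .
\end{equation}
When $\ve=1$ we also choose $t_0$ outside the nowhere dense sets
$\Phi_\tau^{-1}([-2,2])$, so that these sets become compact subsets of $\CC$.

\subsection{An upper bound for $r_\tau$}
We use potential theory on $\CC$, or on the Berkovich line when $\ve=0$
\cite{BR}. In the latter, each closed disc $\zeta(\xi,r)$ is a point, and
\[
 \ell\big(\zeta(\xi,r),\zeta(\xi',r')\big)=-\log\max\{|\xi-\xi'|,r,r'\}.
\]
For signed measures we write
$\la\mu,\mu'\ra=\iint\ell\,d\mu\,d\mu'$ and $Q(\mu)=\la\mu,\mu\ra$, with the
convention that $\ell(p,p)=0$ for $p\in T$. A point is identified with its
Dirac mass, and $\delta_\tau=\frac1k\sum_{p\in\tau}p$.
We need two standard facts.
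\begin{itemize}
\item[(i)] $Q(\mu)\ge0$ if $\mu$ is the difference of two compactly
supported probability measures on $\CC$ of finite energy
\cite[Lemma I.1.8]{ST}. The same holds when $\ve=0$ and $\mu$ is a finite
combination of discs of positive radius with total mass zero. Indeed, then
$Q(\mu)=\int_0^\infty\sum_D\mu(D)^2\,dr/r$, where $D$ runs over the closed
discs of radius $r$.
\item[(ii)] A continuum in $\CC$ of diameter $d>0$ carries a probability
measure of energy at most $\log(4/d)$ \cite[Theorem 5.3.2]{Ra}.
\end{itemize}
Let $d_i$ be the distance from $e_i$ to $(E\cup T)\setminus\{e_i\}$.

\begin{proposition}\label{prop:robin}
For all $m_1,\dots,m_n\ge0$ with sum $1$,
\begin{align*}
 r_\tau\le{}&\sum_{i\ne j}m_im_j\,\ell(e_i,e_j)
   +\sum_i m_i^2\Big(\log\frac1{d_i}+\ve\log 4n\Big)\\
   &-2\sum_i m_i\la e_i,\delta_\tau\ra+Q(\delta_\tau)+O(\ve/n).
\end{align*}
\end{proposition}

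\begin{proof}
Write $\Phi=\Phi_\tau$. If $\ve=1$, let $\omega$ be the equilibrium measure
of $[-2,2]$ and put $\Sigma=\Phi^{-1}([-2,2])$. If $\ve=0$, let $\omega$ be
the point $\zeta(0,1)$ and put $\Sigma=\{|\Phi|\le1\}$. The function
\[
   U=\frac1{kN}\int\log|\Phi-\xi|\,d\omega(\xi)
\]
vanishes on $\Sigma$. Up to a constant, it is the potential of
$\delta_\tau-\mu^*$, where $\mu^*=\Phi^*\omega/(kN)$ is a probability measure
on $\Sigma$. This measure has finite energy, and for $\ve=0$ it is a finite
combination of discs of positive radius. Near $p\in\tau$ we have
\[
   U(t)=\frac1k\,\ell(t,p)+\frac1{kN}\log|\lambda_{\tau,p}|+o(1).
\]
Hence $\la\delta_\tau-\mu^*,\delta_\tau-\mu\ra=r_\tau$ for every probability
measure $\mu$ on $\Sigma$ of the kind allowed in (i), including $\mu^*$.
It follows that
\begin{equation}\label{eq:var}
   0\le Q(\mu-\mu^*)=Q(\delta_\tau-\mu)-r_\tau .
\end{equation}
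We apply this to $\mu=\sum m_i\omega_i$, where $\omega_i$ is chosen as follows.

Let $\ve=1$. The set $\Sigma$ is a finite graph. The valence of a point is
the local degree of $\Phi$ if $\Phi=\pm2$ there, and twice the local degree
otherwise. So the vertices of odd valence are the $e_i$. A connected graph
has an even number of such vertices, and therefore $e_i$ is joined in
$\Sigma$ to some other $e_j$. Thus $\Sigma$ contains a continuum of diameter
at least $d_i/n$ inside the disc $|t-e_i|\le d_i/n$. By (ii), it carries a
probability measure $\omega_i$ with $Q(\omega_i)\le\log(4n/d_i)$.
For $j\ne i$ and $p\in T$, the numbers $\la\omega_i,\omega_j\ra$ and
$\la\omega_i,p\ra$ differ by $O(1/n)$ from $\ell(e_i,e_j)$ and $\ell(e_i,p)$.

Let $\ve=0$. On a disc $|t-e_i|\le r<d_i$, the function $\Phi$ has no pole,
and $\Phi^2-4$ has an odd number of zeros counted with multiplicity.
If the supremum of $|\Phi|$ on this disc exceeded $1$, then $\Phi^2-4$ and
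$\Phi^2$ would have the same number of zeros there, by the Newton polygon.
That number is even. So $\zeta(e_i,r)\in\Sigma$ for all $r<d_i$, and by
continuity $\omega_i:=\zeta(e_i,d_i)$ lies in $\Sigma$. We have
$Q(\omega_i)=\log(1/d_i)$, $\la\omega_i,\omega_j\ra=\ell(e_i,e_j)$ and
$\la\omega_i,p\ra=\ell(e_i,p)$. This argument includes residue
characteristic $2$.

In both cases, expanding \eqref{eq:var} gives the claim.
\end{proof}

\section{The local inequality}\label{sec:local}

In this Section, we prove that $\cE\ge0$ for large $n$, with strict
inequality over $\CC$. The work consists in choosing the weights $m_i$ of
Proposition \ref{prop:robin}.

\subsection{Separation of the branch points}
Let $\varrho_i$ be the distance from $e_i$ to $T$, and put
\[
  M=180n,\qquad \eta=M^{-2\ve},\qquad
  K_{ij}=-\log\max\{|e_i-e_j|,\ \eta\varrho_i,\ \eta\varrho_j\}.
\]
We replace each branch point by $180$ nearby points. The number $180$ only
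serves to make the later subdivisions exact.

\begin{lemma}\label{lm:sep}
There are a set $Z\subset\CC_v$ of $M$ points and a $180$-to-one map
$z\mapsto i(z)$ onto $\{1,\dots,n\}$ such that
$|z-e_{i(z)}|\le M^{-\ve}\varrho_{i(z)}$ and
\begin{equation}\label{eq:sep}
  \ell(z,z')\le K_{i(z)i(z')}+\frac{2\ve}M,\qquad
  \big|\ell(z,p)-\ell(e_{i(z)},p)\big|\le\frac{2\ve}M
\end{equation}
for distinct $z,z'\in Z$ and for $p\in T$. When $\ve=0$, both are equalities.
\end{lemma}

\begin{proof}
List the branch points, each repeated $180$ times, as $\xi_1,\dots,\xi_M$,
and let $\varrho(\xi)$ be the distance from $\xi$ to $T$.

If $\ve=0$, choose $z_1,z_2,\dots$ in turn, with
$|z_\alpha-\xi_\alpha|=\varrho(\xi_\alpha)$ and with $z_\alpha$ at distance at
least $\varrho(\xi_\alpha)$ from $E\cup T$ and from the earlier points.
This is possible because the residue field is infinite. Then
$|z_\alpha-\xi|=\max\{\varrho(\xi_\alpha),|\xi_\alpha-\xi|\}$ for each of those
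points $\xi$, and the equalities follow.

If $\ve=1$, order the list by increasing real part and put
$z_\alpha=\xi_\alpha+\alpha\eta\varrho(\xi_\alpha)$. Let $\alpha>\beta$, and let
$\varrho$ be the larger of $\varrho(\xi_\alpha)$ and $\varrho(\xi_\beta)$.
Since $\xi\mapsto\varrho(\xi)$ is $1$-Lipschitz, $z_\alpha-z_\beta$ differs by
at most $|\xi_\alpha-\xi_\beta|/M$ from
\[
     \xi_\alpha-\xi_\beta+(\alpha-\beta)\eta\varrho .
\]
As $\mathrm{Re}(\xi_\alpha-\xi_\beta)\ge0$, this number has modulus at least
$\max\{|\xi_\alpha-\xi_\beta|,\eta\varrho\}$. This gives the first inequality
of \eqref{eq:sep}. The second follows from
$|z_\alpha-\xi_\alpha|\le\varrho(\xi_\alpha)/M$.
\end{proof}

From now on all measures are supported on $Z\cup T$, and we complete the
pairing $\la\,,\ra$ on the diagonal of $Z$ by
\[
   \la z,z\ra=-\log\big(3^{-\ve}\eta\varrho_{i(z)}\big).
\]
Then
\begin{equation}\label{eq:psd}
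  Q(\mu)\ge0\qquad\text{for every measure $\mu$ on $Z$ of total mass zero.}
\end{equation}
To see this, replace $z$ by the uniform measure on the circle, or by the
Berkovich point, with centre $z$ and radius $3^{-\ve}\eta\varrho_{i(z)}$.
By \eqref{eq:sep} the pairing is unchanged (for $\ve=1$ the discs are
disjoint), and (i) applies.

For $z,z'\in Z$ and distinct $p,q\in T$ we also have
\begin{equation}\label{eq:ptol}
 \la z,z'\ra+\ell(p,q)\ge
 \min\{\ell(z,p)+\ell(z',q),\ \ell(z,q)+\ell(z',p)\}-\ve\log2 .
\end{equation}
For $z\ne z'$ this follows from the identity
\[
 (z-z')(p-q)=(z-p)(z'-q)-(z-q)(z'-p).
\]
For $z=z'$ it follows from $|p-q|\le2^\ve\max\{|z-p|,|z-q|\}$, since the radius
attached to $z$ is at most its distance from $T$.

\subsection{Test measures}
Let $\nu$ be the uniform probability measure on $Z$, and put
\[
  R=\Av_{p\ne q}\la p-\nu,\,q-\nu\ra,\qquad
  Y=\Av_i\log\frac1{\varrho_i}-Q(\nu).
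\]

\begin{definition}{\rm
A \emph{test family} is a finite list of pairs $(\tau,\mu)$, where
$\mu=\rho\nu$ is a probability measure on $Z$, such that every $k$-element
subset $\tau\subset T$ occurs equally often and, averaging over the list,
\begin{equation}\label{eq:adm}
    \Av\rho(z)^2\le b/2\qquad\text{for every }z\in Z .
\end{equation}
Its \emph{value} is
\[
   G=\Av\big[Q(\delta_\tau-\nu)-Q(\delta_\tau-\mu)\big]+(b-1)R .
\]
We denote by $G^*$ the supremum of the values of all test families.
}\end{definition}

\begin{proposition}\label{prop:test}
We have
\[
   \cE\ge G^*-\frac b{n-1}\,Y-O\Big(\frac{\ve\log n}n\Big).
\]
\end{proposition}

\begin{proof}
Fix a test family. For each pair $(\tau,\mu)$ in it, apply
Proposition \ref{prop:robin} with $m_i=\mu\{z:i(z)=i\}$, and average.
By \eqref{eq:adm} and the Cauchy--Schwarz inequality,
$\Av m_im_j\le b/(2n^2)$ for all $i,j$. Also
$\Av Q(\delta_\tau)=(1-1/k)H$. Using the second part of \eqref{eq:sep}, we get
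\begin{equation}\label{eq:step}
 \cE\ge X-2b\Av_p\la\nu,p\ra+(b-1)H+2\Av\la\mu,\delta_\tau\ra
       -O\Big(\frac{\ve\log n}n\Big),
\end{equation}
where
\[
  X=bI-\Av\Big[\sum_{i\ne j}m_im_j\,\ell(e_i,e_j)
       +\sum_im_i^2\log\frac1{d_i}\Big].
\]

For $i\ne j$ write $\ell(e_i,e_j)=K_{ij}+F_{ij}$, so that $F_{ij}\ge0$. Then
\[
    \log\frac1{d_i}\le K_{ii}+\sum_{j\ne i}F_{ij}.
\]
Indeed, either $d_i=\varrho_i$, or $d_i=|e_i-e_j|$ for some $j$, and we have
$K_{ij}\le K_{ii}$. After this substitution, the coefficient of $F_{ij}$ in $X$
is
\[
    \frac b{n(n-1)}-\Av\,(m_im_j+m_i^2)\ge\frac b{n(n-1)}-\frac b{n^2}>0 .
\]
We discard these terms and obtain
\[
 X\ge\frac1{M^2}\sum_{z,z'\in Z}
   \Big(\frac{bn}{n-1}-\Av\rho(z)\rho(z')\Big)K_{i(z)i(z')}
   -\frac b{n(n-1)}\sum_iK_{ii}.
\]
The coefficients in parentheses lie between $0$ and $2b$. By \eqref{eq:sep}
and the definition of $\la z,z\ra$, we may therefore replace
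$K_{i(z)i(z')}$ by $\la z,z'\ra$ at a total cost of $O(\ve/n)$. Thus
\[
  X\ge b\,Q(\nu)-\Av Q(\mu)-\frac b{n-1}Y-O\Big(\frac{\ve\log n}n\Big).
\]
On the other hand,
\[
 G=b\,Q(\nu)-\Av Q(\mu)-2b\Av_p\la\nu,p\ra+(b-1)H+2\Av\la\mu,\delta_\tau\ra .
\]
Comparison with \eqref{eq:step} completes the proof.
\end{proof}

\begin{remark}{\rm
The terms $F_{ij}$ account for branch points that are very close to each
other, and they can be arbitrarily large. Condition \eqref{eq:adm} makes
them harmless, so no information on the reduction of $X_g$ is needed.
}\end{remark}

\subsection{The Cauchy determinant}
For $Z'\subset Z$, let $[Z']$ be the counting measure of $Z'$.

\begin{lemma}\label{lm:cauchy}
Let $\Delta_1,\dots,\Delta_r$ be non-zero effective divisors on $T$ with
disjoint supports, and let $Z_0\subset Z$ have $\sum_a\deg\Delta_a$ elements.
There is a partition $Z_0=Z_1\sqcup\dots\sqcup Z_r$ with
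$\#Z_a=\deg\Delta_a$ and
\[
  \sum_{a<a'}\big\la\Delta_a-[Z_a],\ \Delta_{a'}-[Z_{a'}]\big\ra
  \ge-\ve\,\#Z_0\,\log r .
\]
\end{lemma}

\begin{proof}
For two finite lists $S,S'$, let $(S,S')$ be the product of all $\xi-\xi'$
with $\xi\in S$ and $\xi'\in S'$, and let $\mathrm V(S)$ be the Vandermonde
determinant. Regard the points of $\Delta=\sum\Delta_a$ as independent
variables. Cauchy's formula reads
\[
  \det\Big(\frac1{z-p}\Big)_{z\in Z_0,\ p\in\Delta}
   =\pm\frac{\mathrm V(Z_0)\,\mathrm V(\Delta)}{(Z_0,\Delta)} .
\]
Expand the determinant by Laplace's rule along the groups of columns
$\Delta_a$. Evaluate the minors by the same formula, and divide by the
right-hand side. This gives
\[
  1=\sum\pm\prod_{a<a'}
   \frac{(Z_a,\Delta_{a'})\,(Z_{a'},\Delta_a)}
        {(Z_a,Z_{a'})\,(\Delta_a,\Delta_{a'})},
\]
where the sum is over the partitions with the prescribed cardinalities.
The identity remains valid when points of one $\Delta_a$ coincide.
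There are at most $r^{\#Z_0}$ terms, so one of them has absolute value at
least $r^{-\ve\#Z_0}$. The logarithm of that absolute value is the sum in
the statement.
\end{proof}

\begin{proposition}\label{prop:R}
We have $G^*\ge|R|/500-O(\ve/n)$.
\end{proposition}

\begin{proof}
The family in which $\mu=\nu$ gives $G^*\ge(b-1)R$. So it suffices to prove
$G^*\ge-R/500-O(\ve/n)$.

Split $T$ into six $k$-element sets $\tau_1,\dots,\tau_6$, and put
$\delta_a=\delta_{\tau_a}$ and
$\tilde\delta_a=\frac15\sum_{a'\ne a}\delta_{a'}$.
We use Lemma \ref{lm:cauchy} in three steps.
\begin{enumerate}
\item With the six divisors $30n\,\delta_a$, split $Z$ into sets $Z_a$ of
$30n$ points.
\item With the two divisors $10n\,\delta_a$ and $20n\,\tilde\delta_a$, split
each $Z_a$ into $Z'_a$ and $Z''_a$, of $10n$ and $20n$ points.
\item With the six divisors $10n\,\delta_a$, split $Z':=\bigcup_aZ'_a$ anew
into sets $Z'''_a$ of $10n$ points.
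\end{enumerate}
Let $\nu_a,\nu'_a,\nu''_a,\nu'''_a$ be the uniform probability measures on
these sets. The lemma says that each of
\begin{equation}\label{eq:S}
\begin{split}
  S_1&=\Av_{a\ne a'}\la\delta_a-\nu_a,\ \delta_{a'}-\nu_{a'}\ra,\\
  S_2&=\Av_a\la\delta_a-\nu'_a,\ \tilde\delta_a-\nu''_a\ra,\\
  S_3&=\Av_{a\ne a'}\la\delta_a-\nu'''_a,\ \delta_{a'}-\nu'''_{a'}\ra
\end{split}
\end{equation}
is at least $-O(\ve/n)$. Define $\mu_a=\rho_a\nu$ by
\begin{equation}\label{eq:rho}
 \rho_a=\begin{cases}
   0.4+2.08\cdot\mathbf 1_{Z'_a}+0.22\cdot\mathbf 1_{Z'''_a}&\text{on }Z',\\
   0.96+0.89\cdot\mathbf 1_{Z''_a}&\text{on }Z\setminus Z'.
 \end{cases}
\end{equation}
The mass of $\mu_a$ is
$\frac{0.4}3+\frac{2.3}{18}+\frac{1.92}3+\frac{0.89}9=1$.
On $Z'$ we have
\[
  \sum_a\rho_a^2\le2.7^2+5\cdot0.4^2=8.09,
\]
the largest value being taken on the sets $Z'_a\cap Z'''_a$. On
$Z\setminus Z'$ the sum is $1.85^2+5\cdot0.96^2=8.0305$.
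Both numbers are less than $3b=8.094$. So the pairs $(\tau_a,\mu_a)$, taken
over all splittings of $T$, form a test family.

By completing squares, Lemma \ref{lm:squares} in the Appendix shows that
\begin{equation}\label{eq:squares}
\begin{split}
 \Av_a\big[Q(\delta_a-\nu)-Q(\delta_a-\mu_a)\big]
  &+1.7\Av_{a\ne a'}\la\delta_a-\nu,\ \delta_{a'}-\nu\ra\\
  &\ge\frac{29}{20}S_1+\frac{17}{90}S_2+\frac{11}{180}S_3 .
\end{split}
\end{equation}
The mean of the left-hand side over all splittings is
$G+(2.7-b)R=G+R/500$, and the claim follows.
\end{proof}

\subsection{The optimal assignment}
To control $Y$, and to obtain a gain over $\CC$, we use a second kind of
test family. Split $Z$ into $s$ sets $Z^p$ $(p\in T)$ of equal size so as to
maximize $\sum_p\sum_{z\in Z^p}\ell(z,p)$. By linear programming duality for
the assignment problem, there are real numbers $\kappa_p$ such that the
functions
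\[
    h_p(z)=\ell(z,p)+\kappa_p
\]
satisfy $h_p=\max_qh_q$ on $Z^p$. Put
\[
  h^+=\max_ph_p,\qquad h^-=\min_ph_p,\qquad
  L=\frac1{s-1}\int\big(h^+-\Av_ph_p\big)\,d\nu\ \ge0 .
\]
Since $h^+-h^-\le s\,(h^+-\Av h_p)$ and $s\le12$, we have
\begin{equation}\label{eq:osc}
    \int(h^+-h^-)\,d\nu\le132L .
\end{equation}

\begin{proposition}\label{prop:L}
For $0\le\theta\le1/4$, we have $G^*\ge7\theta L-2|R|-4\ve\theta^2$.
\end{proposition}

\begin{proof}
Let $\nu^p$ be the uniform probability measure on $Z^p$. Put
$\gamma_p=\nu^p-\nu$ and $\gamma_\tau=\frac1k\sum_{p\in\tau}\gamma_p$.
Since $\sum_p\gamma_p=0$,
\[
  L=\frac1{s-1}\Av_p\la p,\gamma_p\ra=-\Av_{p\ne q}\la p,\gamma_q\ra .
\]
Put $V=-\Av_{p\ne q}\la\gamma_p,\gamma_q\ra$, and take
$\mu_\tau=\nu+\theta\gamma_\tau$. At a given point $z$, the density of
$\mu_\tau$ is $1+5\theta$ for one sixth of the sets $\tau$, and $1-\theta$
for the others. Its mean square is $1+5\theta^2\le b/2$, so we have a test
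family.

For any measures $\alpha_p$, with $\alpha_\tau=\frac1k\sum_{p\in\tau}\alpha_p$,
the relation $\sum\gamma_p=0$ gives
\[
 \Av_\tau\la\alpha_\tau,\gamma_\tau\ra
  =\frac{(k-1)-(s-1)}k\Av_{p\ne q}\la\alpha_p,\gamma_q\ra
  =-5\Av_{p\ne q}\la\alpha_p,\gamma_q\ra .
\]
The value of the family is therefore $G=(b-1)R+10\theta L-5\theta^2V$.

If $z\in Z^p$ and $z'\in Z^q$, the minimum in \eqref{eq:ptol} is
$\ell(z,q)+\ell(z',p)$. Hence $\la p-z,\,q-z'\ra\ge-\ve\log2$, and averaging
gives
\[
   R+2L-V=\Av_{p\ne q}\la p-\nu^p,\ q-\nu^q\ra\ge-\ve\log2 .
\]
Thus
$G\ge(b-1-5\theta^2)R+10\theta(1-\theta)L-5\ve\theta^2\log2$, which implies
the claim.
\end{proof}

\begin{proposition}\label{prop:Y}
\ \begin{enumerate}
\item[{\rm(a)}] $Y\le264L+O(\ve)$.
\item[{\rm(b)}] There is an absolute constant $c_0\in(0,1/4]$ such that
$\max\{|R|,L\}\ge c_0$ when $\ve=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
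For $p\ne q$, put $\kappa_{pq}=\ell(p,q)+\kappa_p+\kappa_q$. By \eqref{eq:ptol},
\begin{equation}\label{eq:Gamma}
  \Gamma_{pq}(z,z'):=\la z,z'\ra+\kappa_{pq}-h^-(z)-h^-(z')\ge-\ve\log2 .
\end{equation}

(a) Integrating \eqref{eq:Gamma} gives
$-\kappa_{pq}\le Q(\nu)-2\int h^-d\nu+\ve\log2$.
Let $z\in Z$, and let $p$ be a point of $T$ nearest to $e_{i(z)}$.
By \eqref{eq:norm} and Lemma \ref{lm:sep}, we have $p\ne p_0$ and
$\ell(z,p_0)=\ell(p,p_0)+O(\ve)$. Therefore
\begin{align*}
 \log\frac1{\varrho_{i(z)}}
  &=h_p(z)+h_{p_0}(z)-\kappa_{pp_0}+O(\ve)\\
  &\le2h^+(z)+Q(\nu)-2\int h^-d\nu+O(\ve).
\end{align*}
Average over $z$ and apply \eqref{eq:osc}.

(b) Suppose that $|R|\le\theta$ and $L\le\theta$, where $0<\theta<1$.
We have
\[
  \Av_{p\ne q}\iint\Gamma_{pq}\,d\nu\,d\nu
   =R+2\int\big(\Av_ph_p-h^-\big)\,d\nu\le265\,\theta .
\]
There are at most $132$ pairs $(p,q)$, and $\Gamma_{pq}+\log2\ge0$. So
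\begin{equation}\label{eq:bdd}
   \iint(\Gamma_{pq}+\log2)\,d\nu\,d\nu=O(1)\qquad\text{for each pair }p\ne q .
\end{equation}

By \eqref{eq:osc}, the set $Z_*=\{h^+-h^-\le264\,\theta\}$ has measure at
least $1/2$. Fix $z_*\in Z_*$. Choose a M\"obius transformation $\chi$ that
sends three points of $T$ to $0,1,\infty$, in such an order that
$|\chi(z_*)|\le1$ and $\mathrm{Re}\,\chi(z_*)\le1/2$. Up to constants,
$\log|\chi|$ and $\log|\chi-1|$ are differences of two of the $h_p$.
So they vary by $O(\theta)$ on $Z_*$. The same is then true of $|\chi|^2$ and
$|\chi-1|^2$, and hence of $\mathrm{Re}\,\chi$ and $(\mathrm{Im}\,\chi)^2$.
Fixing the sign of $\mathrm{Im}\,\chi$, we find a subset of $Z_*$ of measure
at least $1/4$ on which $\chi$ varies by $O(\sqrt\theta)$.

Let $p,q$ be the points sent to $1,\infty$. For distinct $z,z'$ in this subset,
\begin{align*}
  \Gamma_{pq}(z,z')&\ge\ell(z,z')+\ell(p,q)-\ell(z,p)-\ell(z',q)\\
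   &=\log\frac{|\chi(z)-1|}{|\chi(z)-\chi(z')|}
   \ \ge\ \frac12\log\frac1\theta-O(1).
\end{align*}
These pairs $(z,z')$ have measure at least $1/16-1/M\ge1/20$.
By \eqref{eq:bdd}, $\log(1/\theta)=O(1)$, which proves (b).
\end{proof}

\subsection{Positivity of the energy}

\begin{theorem}\label{thm:local}
There is an absolute constant $n_0$ such that every Pell configuration of
size $n\ge n_0$ over $\CC_v$ has $\cE\ge0$. If $\CC_v=\CC$, then $\cE>0$.
\end{theorem}

\begin{proof}
Propositions \ref{prop:R} and \ref{prop:L} give
\begin{equation}\label{eq:RL}
  |R|\le500\,G^*+O(\ve/n),\qquad
  7\theta L\le1001\,G^*+4\ve\theta^2+O(\ve/n)
\end{equation}
for $0\le\theta\le1/4$. With $\theta=1/4$ we get $L\le572\,G^*+O(\ve)$.
Then Proposition \ref{prop:Y}(a) gives $Y\le264\cdot572\,G^*+O(\ve)$,
and Proposition \ref{prop:test} becomes
\[
  \cE\ge\Big(1-\frac{5\cdot10^5}{n-1}\Big)G^*-O\Big(\frac{\ve\log n}n\Big).
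\]
If $\ve=0$, then $G^*\ge0$ by \eqref{eq:RL}, so $\cE\ge0$ for $n>10^6$.

If $\ve=1$, then $|R|\ge c_0$ or $L\ge c_0$, by Proposition \ref{prop:Y}(b).
In the first case $500\,G^*\ge c_0-O(1/n)$. In the second, \eqref{eq:RL} with
$\theta=c_0$ gives $1001\,G^*\ge3c_0^2-O(1/n)$. So for large $n$ the number
$G^*$ exceeds a positive absolute constant, and $\cE>0$.
\end{proof}

\section{The number of periodic Toda-lattice solutions}

In this Section, we add up the local inequalities and obtain the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $g_0$ such that the following statements hold
for every hyperelliptic curve $X_g$ over $\CC$ of genus $g\ge g_0$.
\begin{enumerate}
\item There are at most ten non-Weierstrass points $P$ for which the solution
$\cV_{P,P}$ of the Toda lattice is periodic. Equivalently,
\[
     \#\bigcup_{N>g}\Xi_{2N}\le10 .
\]
\item Every torsion packet of $X_g$ has at most eleven non-Weierstrass points.
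\item For each non-Weierstrass point $P_1$, there are at most ten
non-Weierstrass points $P_2\ne\iota P_1$ for which the solution
$\cV_{P_1,P_2}$ is periodic.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $g_0$ with $2g_0+2\ge n_0$. If (1) or (2) fails, then
Proposition \ref{prop:pell} provides a Pell configuration of size
$n=2g+2$ over a number field $\FF$. For each place $v$ of $\FF$, let $\cE_v$
be its energy over $\CC_v$, for the absolute value that extends the usual one
on $\QQ_v$. By \eqref{eq:E}, $\cE_v$ is a linear combination of terms
$\log|\alpha|_v$, in which the numbers $\alpha\in\FF^\times$ and the real
coefficients do not depend on $v$. The product formula gives
\[
     \sum_v[\FF_v:\QQ_v]\,\cE_v=0 .
\]
By Theorem \ref{thm:local}, every term is non-negative and the archimedean
terms are positive. This is a contradiction.

Statement (3) follows from Lemma \ref{lm:per} and from (2), applied to the
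packet of $\iota P_1$, since $\iota P_1$ is itself one of the points counted
in (2).
\end{proof}

Since $P$ and $\iota P$ have the same $x$-coordinate and the same order,
(1) says that the systems of division polynomials defining the sets
$\Xi_{2N}$ have at most five roots $x$ in all. In particular, at most five
different minimal periods occur on one curve.

\begin{corollary}\label{cor:all}
There is an absolute constant $C$ such that every torsion packet on every
complex hyperelliptic curve of genus $g\ge2$ has at most $C$ non-Weierstrass
points. In particular $\#\Xi\le C$.
\end{corollary}

\begin{proof}
For $g\ge g_0$ use Theorem \ref{thm:main}. For each of the finitely many
remaining genera, the size of a torsion packet on a complex curve is bounded
in terms of $g$ alone \cite{Ku,Y}; explicitly, it is at most
$3.2\cdot10^{11}g^{17/3}$ \cite[Theorem 1.4]{YYZ}.
\end{proof}

\begin{example}\label{ex:four}{\rm
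For $a^2\ne1$, consider the curve of genus $g$
\[
    y^2=t^{2g+2}+2a\,t^{g+1}+1 .
\]
The function $y-t^{g+1}-a$ has constant norm $a^2-1$. Its divisor is therefore
$(g+1)(P-\iota P)$, where $P$ is a point over $t=\infty$. By the symmetry
$t\mapsto1/t$, the same relation holds for the points over $t=0$.
Sending a branch point to infinity, we obtain a curve $X_g$ with
$\#\Xi_{2g+2}\ge4$.

Thus, for $g\ge g_0$, the largest size of the torsion packet of the
Weierstrass points on a hyperelliptic curve of genus $g$ lies between $2g+6$
and $2g+12$.
}\end{example}

\begin{remark}{\rm
We close with two limitations of the result.
\begin{itemize}
\item[(1)] We expect that $\#\Xi\le4$ for all large $g$, which would be sharp
by Example \ref{ex:four}. This would answer the question of \cite{BZ} in large
genus. It amounts to excluding three Hill discriminants with distinct poles
and the same band edges. Our argument excludes six, and we have not been able
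to lower this number.
\item[(2)] The constant $g_0$ can be computed from the proof. The value
obtained is very large, mainly because of Proposition \ref{prop:Y}(b), and we
have not tried to reduce it.
\end{itemize}
}\end{remark}

\appendix
\section{Completion of squares}

\begin{lemma}\label{lm:squares}
The measures defined by \eqref{eq:rho} satisfy \eqref{eq:squares}.
\end{lemma}

\begin{proof}
For a family of measures $\alpha=(\alpha_1,\dots,\alpha_6)$, let $\bar\alpha$
be the mean and put $\alpha_a^\circ=\alpha_a-\bar\alpha$. For two families,
\begin{align*}
 \Av_a\la\alpha_a,\beta_a\ra
   &=\la\bar\alpha,\bar\beta\ra+\Av_a\la\alpha^\circ_a,\beta^\circ_a\ra,\\
 \Av_{a\ne a'}\la\alpha_a,\beta_{a'}\ra
   &=\la\bar\alpha,\bar\beta\ra-\frac15\Av_a\la\alpha^\circ_a,\beta^\circ_a\ra .
\end{align*}
So the difference of the two sides of \eqref{eq:squares} is the sum of a part
that involves the means and a part that involves the centred families.
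We show that each part is non-negative. Pairings are written as products.

\smallskip\noindent
\emph{The means.} Put $\Pi=\bar\delta-\nu$ and $W=\bar\nu'-\bar\nu''$.
The families $(\nu_a)$ and $(\tilde\delta_a)$ have means $\nu$ and $\bar\delta$.
Since $\nu=\frac13\bar\nu'+\frac23\bar\nu''$, we find
\[
  \bar\nu'=\bar\nu'''=\nu+\tfrac23W,\qquad \bar\nu''=\nu-\tfrac13W,\qquad
  \bar\mu=\tfrac{4.7}{18}\bar\nu'+\tfrac{13.3}{18}\bar\nu''
         =\nu-\tfrac{13}{180}W .
\]
The first part is therefore
\begin{align*}
  2.7\,\Pi^2&-\big(\Pi+\tfrac{13}{180}W\big)^2-\tfrac{29}{20}\Pi^2
   -\tfrac{17}{90}\big(\Pi-\tfrac23W\big)\big(\Pi+\tfrac13W\big)\\
  &-\tfrac{11}{180}\big(\Pi-\tfrac23W\big)^2
   \ =\ \tfrac{311}{32400}\,W^2 .
\end{align*}
This is non-negative by \eqref{eq:psd}.

\smallskip\noindent
\emph{The centred families.} Write $\delta,A,B,C,\mu$ for the centred forms of
$\delta_a,\nu'_a,\nu''_a,\nu'''_a,\mu_a$. The centred forms of $\nu_a$ and
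$\tilde\delta_a$ are $(A+2B)/3$ and $-\delta/5$, and \eqref{eq:rho} gives
\[
    18\mu=2.08A+1.78B+0.22C .
\]
The second part is the mean over $a$ of
\begin{align*}
  2\delta\mu-\mu^2-\tfrac{17}{50}\delta^2
  &+\tfrac{29}{100}\big(\delta-\tfrac13(A+2B)\big)^2\\
  &+\tfrac{17}{90}(\delta-A)\big(\tfrac15\delta+B\big)
   +\tfrac{11}{900}(\delta-C)^2 .
\end{align*}
All terms containing $\delta$ cancel. What remains, multiplied by $324$, is
\begin{align*}
  &10.44\,(A+2B)^2-61.2\,AB+3.96\,C^2-(2.08A+1.78B+0.22C)^2\\
  &\qquad=6.1136A^2+38.5916B^2+3.9116C^2\\
  &\qquad\qquad-26.8448AB-0.9152AC-0.7832BC .
\end{align*}
As a form in three real variables this is positive definite, because
$27|AB|\le5A^2+37B^2$ and $|AC|+|BC|\le\frac12A^2+\frac12B^2+C^2$.
It is thus a sum of squares of linear forms. The measures $A,B,C$ are supported
on $Z$ and have total mass zero, so the second part is non-negative by
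\eqref{eq:psd}.
\end{proof}

\end{document}
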